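\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hb}{\mathcal{H}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\tH}{\tilde H}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Energy-critical magnetic Schr\"odinger]{Energy-critical Schr\"odinger equation with an arbitrary bounded magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
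We consider the Cauchy problem in $\R^3$ for the quintic equation
\begin{equation}\label{eq:nls}
\ii\partial_tu=-(\nabla+\ii A(x))^2u+V(x)u+\mu|u|^4u,\qquad \mu=\pm1,
\end{equation}
with a magnetic field that is only bounded and measurable. The electric potential may be absent, bounded, or of quadratic growth. We prove that the defocusing equation is globally well-posed for all data of finite energy. We also carry over to this setting the recent Euclidean theorem on the focusing equation below the ground state. The usual Strichartz estimates are false for such fields. They are replaced by a scale-invariant $L^4_tL^\infty_x$ estimate, whose defect of compactness is described by magnetic shifts and dilations.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the evolution of finite energy data under \eqref{eq:nls}, in the defocusing case $\mu=1$ and in the focusing case $\mu=-1$. In three dimensions the quintic power is energy-critical. A function can be concentrated without changing its energy, so the conservation laws alone do not exclude blow-up. With $\nabla_A=\nabla+\ii A$ one has the gauge relation
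\[
\nabla_A(e^{\ii\varphi}u)=e^{\ii\varphi}\nabla_{A+\nabla\varphi}u ,
\]
and for this reason hypotheses should be placed on the field $B=\curl A$. We ask whether \eqref{eq:nls} is globally well-posed when all that is known of the field is $B\in L^\infty$.

Without external fields the defocusing problem was solved by Bourgain \cite{Bo99} for radial data, and by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. The radial focusing theorem of Kenig and Merle \cite{KM} has recently been extended to general three-dimensional data in a preprint of Su and Zhao \cite{SZ} (see also \cite{CH}). Killip, Visan and Zhang \cite{KVZ} treated radial data in quadratic electric potentials. The results closest to ours are those of Jao \cite{Jao1,Jao2}. He allows arbitrary data when $A=0$ and $V\ge\delta|x|^2$ is smooth, with bounded derivatives of all orders $\ge2$.

For magnetic fields that do not decay, the Cauchy theory begins with the work of Cazenave and Esteban \cite{CE} on constant fields. It was developed in \cite{dB,NS,Mi} from the parametrix of Yajima \cite{Ya}, which needs a smooth field with $|\partial^\alpha B(x)|\le C_\alpha(1+|x|)^{-1-\epsilon}$ for all $\alpha\neq0$. This condition forces $B$ to tend to a constant at infinity, and it is still present in the recent linear theory of Frey and Weng \cite{FW}. Strichartz estimates for decaying potentials can be found in \cite{DFVV}, and weak solutions for rough potentials in \cite{AMS}. For a general bounded field, and already for a smooth periodic one, even local well-posedness of \eqref{eq:nls} in the energy space appears to have been open.

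There is a reason for this. A fast particle can be guided along a plane on which the field changes sign, and as a result every estimate of $e^{\ii t\nabla_A^2}$ from $L^2$ to $L^q_tL^r_x$, $r>2$, fails for $B=(0,0,\sin x_1)$, even on a bounded time interval. A second difficulty is that a general field has no symmetries by which a concentrating solution could be brought back to the origin. In the stationary subcritical problem, Devillanova and Tintarev \cite{DT} overcame the latter by means of magnetic shifts
\begin{equation}\label{eq:DT}
u\mapsto e^{\ii\varphi_y}u(\cdot-y),\qquad |A(x)+\nabla\varphi_y(x)|\le\|B\|_\infty|x-y| .
\end{equation}
These are not symmetries, since they replace the field by a translate of itself. Still, the bound in \eqref{eq:DT} is uniform in $y$, and this is enough to produce limit problems and a cocompactness theorem. We take this idea as our starting point. We combine the shifts with dilations, and we argue by induction on the energy for the whole class of bounded fields at once. This class \emph{is} invariant, and at a concentrating profile the limit field is zero.

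Dispersion is also obtained from a gauge that is controlled by $\|B\|_\infty$ alone. In it the potential is smooth at a prescribed scale, up to a small solenoidal remainder. For the smooth part we use the pseudoconformal law \cite{GV}, in which the field appears as in the magnetic virial identities of \cite{FV}. It gives the Euclidean decay up to a small constant error, and a level set argument of the kind used in \cite{Bo93} absorbs the error without loss of derivatives. Several other devices are borrowed. Smoothing the coefficients while subdividing time goes back to \cite{BC,Ta}, see also \cite{BGT}. The norm $L^4_tL^\infty_x$ was used for the local theory in \cite{BSS}. Removing one bubble at a time is Bourgain's method \cite{Bo99}. Decoupling of profiles by local smoothing is due to Keraani \cite{Ke}, and the use of extinction of a profile follows \cite{IP}.

Section~2 fixes the notation and the class of operators. In Section~3 we construct the gauges and the operator that arises in the limit of magnetic shifts. Section~4 contains the dispersive estimates at unit frequency. In Section~5 we sum them, and we prove the vanishing lemmas that control interactions. In Section~6 we split off one profile and follow its evolution. Section~7 applies all this to \eqref{eq:nls}. The Appendix gives the counterexample mentioned above, and shows that our bounds fail if the field is allowed to grow, however slowly.

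The main results are Theorem~\ref{thm:Z}, the linear estimate, and Theorem~\ref{thm:defoc}. The latter states that the defocusing equation is globally well-posed in the energy space for every bounded field, and for every $V$ that differs by a bounded function from the square of a Lipschitz function. Even for $A=0$ this removes the smoothness and confinement assumptions from the three-dimensional theorem of \cite{Jao2}. Theorem~\ref{thm:foc} is the focusing counterpart, and it is the only one of our results that depends on the preprint \cite{SZ}.

\section{Notation and elementary estimates}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\R^3)$, and $\|\cdot\|_r$ for the norm of $L^r(\R^3)$. The letter $I$ denotes a compact time interval, and $L^qL^r=L^q(I;L^r(\R^3))$.

Let $A\in C(\R^3,\R^3)$, and let $B=\curl A$ in the sense of distributions. For $0\le V\in L^\infty_{\rm loc}$ set
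\[
\D f=(\nabla_Af,V^{1/2}f),\qquad \En=\{f\in L^2:\D f\in L^2\},\qquad \|f\|_\En=\|\D f\| .
\]
Let $H=-\nabla_A^2+V$ be the self-adjoint operator of the form $\|\D f\|^2$. The space $C_0^\infty$ is a form core for $H$, and an operator core if $A$ and $V$ are smooth. The diamagnetic inequalities
\begin{equation}\label{eq:dia}
|\nabla|f||\le|\nabla_Af|,\qquad |e^{-sH}f|\le e^{s\Delta}|f|
\end{equation}
hold, see \cite{Si,LS}. The first one gives the sharp Sobolev inequality
\begin{equation}\label{eq:sob}
\|f\|_6^6\le S^{-2}\|\nabla_Af\|^6,\qquad S=\|\nabla(1+|x|^2/3)^{-1/2}\|^2 .
\end{equation}
The second one gives $\|e^{-sH}f\|_\infty\le Cs^{-3/4}\|f\|$, hence $\|f\|_\infty\le C\lambda^{-1/4}\|(H+\lambda)f\|$ for all $\lambda>0$, and so
\begin{equation}\label{eq:agmon}
\|f\|_\infty\le C\|f\|^{1/4}\|Hf\|^{3/4},\qquad f\in D(H),
\end{equation}
with an absolute constant.

\begin{lemma}\label{lem:weight}
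Let $f\in D(H)$, and let $\rho\ge0$ be Lipschitz with $\rho^2f\in L^2$. Then
\begin{equation}\label{eq:weight}
\|\rho\D f\|^2\le2\|\rho^2f\|\|Hf\|+4\|\nabla\rho\|_\infty^2\|f\|^2 .
\end{equation}
If $W\ge0$, $\|\nabla W\|_\infty\le b$ and $W^2\le V+b$, then $\|W^2f\|\le C(\|Hf\|+b\|f\|)$.
\end{lemma}
\begin{proof}
For bounded $\rho$ we test $Hf$ with $\rho^2f$ and get
\[
\|\rho\D f\|^2\le\|\rho^2f\|\|Hf\|+2\|\nabla\rho\|_\infty\|f\|\|\rho\nabla_Af\| ,
\]
which implies \eqref{eq:weight}. In general we use $\min(\rho,R)$ and let $R\to\infty$. For the last assertion take $\rho=\min(W,R)$, combine \eqref{eq:weight} with $\|\rho^2f\|^2\le\|\rho\D f\|^2+b\|\rho^2f\|\|f\|$, and let $R\to\infty$.
\end{proof}

Our hypotheses on \eqref{eq:nls} are the following.
\begin{itemize}
\item[$\mathbf{(B)}$] $B\in L^\infty(\R^3)$.
\item[$\mathbf{(V)}$] $V$ is real, and $V-W^2\in L^\infty(\R^3)$ for some Lipschitz function $W\ge0$.
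\end{itemize}
Condition $\mathbf{(V)}$ holds for bounded $V$. It also holds, with $W=(1+V-\inf V)^{1/2}$, whenever $V$ is bounded from below and has bounded Hessian, since then $|\nabla V|^2\le C(V-\inf V)$.

\begin{definition}
Fix $\kappa\in(0,\frac12]$. For $b>0$ we write $H\in\Hb_b$ if, for some $W\ge0$,
\begin{equation}\label{eq:class}
\|B\|_\infty\le b,\qquad\|\nabla W\|_\infty\le b,\qquad\|V-W^2\|_\infty\le b,\qquad V\ge\kappa b .
\end{equation}
From now on $H\in\Hb_b$, and the constants implied by $\lesssim$ depend only on $\kappa$.
\end{definition}

\begin{remark}\label{rem:norm}
Adding a constant to $V$ multiplies solutions by a time-dependent phase. Under $\mathbf{(B)}$ and $\mathbf{(V)}$ we may therefore first make $V\ge0$, then choose $b$ so that the first three bounds in \eqref{eq:class} hold with $b/2$, and finally add $\kappa b$ to $V$. So there is no loss in assuming $H\in\Hb_b$. The energy space is then $\En=\{f:f,\nabla_Af,Wf\in L^2\}$. The freedom to take $\kappa$ small will matter only for $\mu=-1$.
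\end{remark}

The letters $M,N$ denote integer powers of $2$ that are $\ge\sqrt b$. Let $P_{\le N}=1_{[0,N^2]}(H)$ and $P_N=P_{\le N}-P_{\le N/2}$, except that $P_N=P_{\le N}$ for the smallest $N$. The norms $\|P_Nf\|_\En$ and $N\|P_Nf\|$ are comparable.

Let $Z(I)=L^4(I;L^\infty)$, and let $X(I)$ be the space of $u\in C(I;\En)$ for which
\[
\|u\|_X=\sup_I\|u(t)\|_\En+\|(\ii\partial_t-H)u\|_{L^1(I;\En)}<\infty .
\]
With $t_0=\min I$ and $h=(\ii\partial_t-H)u$ we have
\begin{equation}\label{eq:duh}
u(t)=e^{-\ii(t-t_0)H}u(t_0)-\ii\int_I1_{s<t}\,e^{-\ii(t-s)H}h(s)\dd s .
\end{equation}
By Minkowski's inequality, a bound by $\|f\|_\En$ for a mixed Lebesgue norm of $e^{-\ii tH}P_Nf$, or of its magnetic gradient, yields the same bound for $P_Nu$ by $\|P_Nu\|_X$. For the same reason
\begin{equation}\label{eq:sq}
\sum_N\|P_Nu\|_X^2\le4\|u\|_X^2 .
\end{equation}

Finally, let $\lambda$ be an integer power of $2$. The dilation
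\begin{equation}\label{eq:dil}
u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x),\qquad(A,W,V)\mapsto(\lambda A,\lambda W,\lambda^2V)(\lambda x)
\end{equation}
changes $b$ to $\lambda^2b$, $I$ to $\lambda^{-2}I$ and $P_N$ to $P_{\lambda N}$. It preserves the form of \eqref{eq:nls}, the number $b|I|$, and the norms of $\En$, $L^6$, $X$ and $Z$.

\section{Magnetic shifts and the limit operator}
Fix a radial $0\le\eta\in C_0^\infty(\{|x|<1\})$ with integral $1$. Given a length $\ell>0$, put $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$ and
\[
\tilde A=\eta_\ell*A,\quad\tilde B=\eta_\ell*B,\quad\tilde W=\eta_\ell*W,\quad\tilde V=\tilde W^2,\quad\tH=-\nabla_{\tilde A}^2+\tilde V .
\]
Then
\begin{equation}\label{eq:smooth}
|\tilde B|+|\nabla\tilde W|\lesssim b,\qquad|\nabla\tilde B|+|\nabla^2\tilde W|\lesssim b/\ell .
\end{equation}

\begin{lemma}\label{lem:gauge}
There is $\varphi\in C^1(\R^3)$ such that $A+\nabla\varphi=\tilde A+a$, where $\dv a=0$ and $\|a\|_\infty\lesssim b\ell$. If $A$ is replaced by $A+\nabla\varphi$ in $H$, then $D(H)=D(\tH)$ and
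\begin{equation}\label{eq:diff}
\|(H-\tH)f\|\lesssim b\ell\|f\|_\En+(b+b^2\ell^2)\|f\| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma=(4\pi|x|)^{-1}$ and $G=\Gamma-\eta_\ell*\Gamma$. By Newton's theorem $G=0$ for $|x|\ge\ell$, and by scaling $\|\nabla G\|_1=C\ell$. We have
\[
A-\tilde A=-\Delta(G*A)=\curl(G*B)-\nabla\dv(G*A).
\]
Take $a=\curl(G*B)$ and $\varphi=\dv(G*A)$. The field $a$ is continuous, and hence so is $\nabla\varphi$.

Let now $A$ denote $\tilde A+a$. As $a$ and $V^{1/2}-\tilde W$ are bounded, the forms of $H$ and $\tH$ have the same domain. As $\dv a=0$, their difference is the form of the operator
\[
-2\ii a\cdot\nabla_A-|a|^2+V-\tilde W^2 .
\]
Here $|V-\tilde W^2|\le b+b\ell(2W+b\ell)$ and $W\lesssim V^{1/2}$. So this operator maps $\En$ to $L^2$ with the bound \eqref{eq:diff}, and the operator domains coincide.
\end{proof}

All our estimates are gauge invariant, and we use this gauge whenever $H$ is compared with $\tH$. The next lemma is the version of \eqref{eq:DT} for measurable fields.

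\begin{lemma}\label{lem:shift}
For every $y\in\R^3$ there is $\varphi_y\in C^1(\R^3)$ such that $A_y=A+\nabla\varphi_y$ satisfies
\[
|A_y(x)|+|\dv A_y(x)|\lesssim b(1+|x-y|).
\]
\end{lemma}
\begin{proof}
Take $\ell=1$ and $\hat A(x)=\int_0^1s\,\tilde B(y+s(x-y))\times(x-y)\dd s$. Since $\curl\hat A=\tilde B$, the field $A_y=\hat A+a$ differs from $A$ by a gradient. The bound follows from \eqref{eq:smooth}.
\end{proof}

Note that $\hat A+a$ is computed from $B$ alone. Thus every bounded solenoidal field has a continuous potential.

By a \emph{magnetic shift to $y$} we mean the replacement of $u$ by $(e^{-\ii\varphi_y}u)(\cdot+y)$ and of $(A,W,V)$ by $(A_y,W,V)(\cdot+y)$. It preserves the class $\Hb_b$, the form of \eqref{eq:nls}, and all the norms above.

\begin{definition}
A sequence $H_k\in\Hb_{b_k}$ is \emph{asymptotically flat} if
\[
b_k\to0,\qquad|A_k(x)|+|\dv A_k(x)|\lesssim b_k(1+|x|),\qquad W_k(0)\to m<\infty .
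\]
Its \emph{limit operator} is $H_\infty=-\Delta+m^2$. We put $\D_\infty f=(\nabla f,mf)$ and denote by $\En_\infty\subset L^6$ the completion of $C_0^\infty$ in the norm $\|\D_\infty f\|$. Objects attached to $H_k$ carry the index $k$, and
\[
\iota_k=H_k^{-1/2}H_\infty^{1/2}:\En_\infty\to\En_k .
\]
\end{definition}

The maps $\iota_k$ are unitary. They let us compare functions that lie in different energy spaces.

\begin{lemma}\label{lem:limit}
Let $(H_k)$ be asymptotically flat.
\begin{itemize}
\item[(i)] If $\Phi$ is bounded and has finitely many discontinuities, then $\Phi(H_k)\to\Phi(H_\infty)$ strongly in $L^2$. For $\Phi(s)=e^{-\ii ts}$ the convergence is locally uniform in $t$.
\item[(ii)] If $\psi\in C_0^\infty$, then $H_k\psi\to H_\infty\psi$ in $L^2$ and $\|\iota_k\psi-\psi\|_{\En_k}\to0$.
\item[(iii)] We have $\D_k\iota_kf\to\D_\infty f$ in $L^2$ and $\iota_kf\to f$ in $L^6$, uniformly for $f$ in compact subsets of $\En_\infty$.
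\end{itemize}
\end{lemma}
\begin{proof}
The functions $A_k$, $\dv A_k$ and $V_k-m^2$ tend to zero in $L^\infty_{\rm loc}$. Hence $H_k\psi\to H_\infty\psi$ and $\D_k\psi\to\D_\infty\psi$. Since $C_0^\infty$ is a core for $H_\infty$, we have strong resolvent convergence. As $H_\infty$ has no eigenvalues, (i) follows, see \cite[Section VIII.7]{RS}. Taking $\Phi(s)=s^{1/2}/(1+s)$ we get $H_k^{1/2}\psi=\Phi(H_k)(1+H_k)\psi\to H_\infty^{1/2}\psi$, which completes (ii). By (ii) and \eqref{eq:sob}, the limits in (iii) hold for $f\in C_0^\infty$. The maps involved are linear and uniformly bounded, so (iii) follows.
\end{proof}

\section{A dispersive lemma of pseudoconformal type}
In this section $b\le1$. Given $\tau\in[b,1]$, we take $\ell=1/\tau$ and $T=\tau/b\ge1$, so that \eqref{eq:diff} becomes
\begin{equation}\label{eq:diffT}
\|(H-\tH)f\|\lesssim T^{-1}(\|f\|_\En+\|f\|).
\end{equation}
Thus $\tH$ approximates $H$ during the time $T$. In this time the field turns the velocity of a classical particle by an angle $O(\tau)$.

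Put $p=-\ii\nabla_{\tilde A}$ and $\tilde B_{jn}=\partial_j\tilde A_n-\partial_n\tilde A_j$. We shall use the identities
\begin{equation}\label{eq:comm}
\ii[\tH,x_n]=2p_n,\qquad\ii[\tH,p_n]=\sum_j(p_j\tilde B_{jn}+\tilde B_{jn}p_j)-\partial_n\tilde V .
\end{equation}

\begin{lemma}\label{lem:pc}
For $|t|\le T$, $y\in\R^3$ and $f\in D(\tH)$,
\[
\|e^{-\ii t\tH}f\|_\infty\lesssim\bigl((1+|t|)^{-3/2}+\tau^{3/2}\bigr)\bigl(\|f\|+\|\tH f\|+\||x-y|^2f\|\bigr).
\]
\end{lemma}
\begin{proof}
We may assume that $y=0$ and that the last factor equals $1$. For $|t|\le1$ use \eqref{eq:agmon}. Complex conjugation reverses time and the sign of $A$, so let $1\le t\le T$. Put $u(s)=e^{-\ii s\tH}f$ for $0\le s\le t$. Since $\|u\|$ and $\|\tH u\|$ are constant, Lemma~\ref{lem:weight} gives
\begin{equation}\label{eq:pc1}
\|\tilde W^2u\|+\|\tilde Wu\|+\|p^2u\|\lesssim1 .
\end{equation}
The function $\rho=|x|(1+|x|^2/R^2)^{-1/2}$ satisfies $|\nabla\rho|\le1$ and $|\Delta\rho^2|\lesssim1$, and
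\[
(\ii\partial_s-\tH)(\rho^2u)=4\rho\nabla\rho\cdot\nabla_{\tilde A}u+(\Delta\rho^2)u .
\]
By \eqref{eq:weight}, the finite number $K=\sup_s\|\rho^2u\|$ obeys $K\le1+Ct(K^{1/2}+1)$. Letting $R\to\infty$ and using \eqref{eq:weight} again, we obtain
\begin{equation}\label{eq:pc2}
\||x|^2u\|\lesssim t^2,\qquad\||x|u\|+\||x|pu\|\lesssim t .
\end{equation}

Let $J=x-2sp$, so that $J^2=|x|^2-2s\Lambda+4s^2p^2$ with $\Lambda=2x\cdot p-3\ii$. By \eqref{eq:pc1} and \eqref{eq:pc2}, the number $Y=\sup_s\|J^2u\|$ is finite. For $s>0$ we have $J=2\ii s\nabla_{A'}$ with $A'=\tilde A-x/(2s)$. The operator $-\nabla_{A'}^2$ is essentially self-adjoint on $C_0^\infty$, so $u(s)$ lies in its domain. Applying \eqref{eq:agmon} to this operator, and \eqref{eq:weight} with the weights $|x|$ and $\tilde W$, we find
\begin{equation}\label{eq:pc3}
\|u(t)\|_\infty\lesssim(Y/t^2)^{3/4},\qquad t^{-1}\||x|Ju\|+\|\tilde WJu\|\lesssim Y^{1/2}+1 .
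\end{equation}

We compute the evolution of $J^2u$. One has $\ii[p^2,|x|^2]=2\Lambda$ and, by \eqref{eq:comm},
\[
\ii[p^2,\Lambda]=4p^2+2\sum_{j,n}x_n(2\tilde B_{jn}p_j-\ii\partial_j\tilde B_{jn}).
\]
Now $-2sp_j=J_j-x_j$, and $\sum x_n\tilde B_{jn}x_j=0$ by antisymmetry. Also $\ii[\tilde V,J_n]=2s\partial_n\tilde V$. Therefore $(\ii\partial_s-\tH)J^2u=\ii\mathcal Ru$ in the sense of distributions, where
\begin{align*}
\mathcal R&=\partial_sJ^2+\ii[\tH,J^2]\\
&=4\sum_{j,n}x_n\tilde B_{jn}J_j+4\ii s\sum_{j,n}x_n\partial_j\tilde B_{jn}+4s\nabla\tilde V\cdot J+4\ii s^2\Delta\tilde V .
\end{align*}
By \eqref{eq:smooth} we have $|\nabla\tilde B|\lesssim b\tau$, $|\nabla\tilde V|\lesssim b\tilde W$ and $|\Delta\tilde V|\lesssim b\tau(1+\tilde W)$. Since $bt\le\tau$, the estimates \eqref{eq:pc1}--\eqref{eq:pc3} give
\[
\|\mathcal Ru\|\lesssim bt(Y^{1/2}+1)+b\tau t^2\le\tau(Y^{1/2}+1)+\tau^2t .
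\]
Both $J^2u$ and $\mathcal Ru$ are bounded in $L^2$, the former is weakly continuous with initial value $|x|^2f$, and $C_0^\infty$ is a core for $\tH$. So Duhamel's formula applies, and
\[
Y\le1+C\tau t(Y^{1/2}+1)+C\tau^2t^2 .
\]
Hence $Y\lesssim1+\tau^2t^2$, and the lemma follows from \eqref{eq:pc3}.
\end{proof}

\begin{corollary}\label{cor:ext}
For $1\le|t|\le1/b$ and $f\in D(H)$,
\[
\|e^{-\ii tH}f\|_\infty\lesssim\bigl(|t|^{-3/2}+(b|t|)^{1/8}\bigr)\bigl(\|f\|+\|Hf\|+\||x|^2f\|\bigr).
\]
\end{corollary}
\begin{proof}
Normalize the last factor and take $\tau=(b|t|)^{1/2}$, so that $|t|=\tau T$. By \eqref{eq:diffT} and Duhamel's formula, $d=e^{-\ii tH}f-e^{-\ii t\tH}f$ satisfies $\|d\|\lesssim\tau$ and $\|\tH d\|\lesssim1$. Thus $\|d\|_\infty\lesssim\tau^{1/4}$ by \eqref{eq:agmon}, and Lemma~\ref{lem:pc} bounds $e^{-\ii t\tH}f$.
\end{proof}

In the next proof the smoothing scale is chosen according to the level set that is being measured.

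\begin{proposition}\label{prop:unit}
If $b|I|\le1$ and $f=P_{\le1}f$, then $\|e^{-\ii tH}f\|_{L^{7/2}L^\infty}\lesssim\|f\|$.
\end{proposition}
\begin{proof}
Let $\|f\|=1$ and $u(t)=e^{-\ii tH}f$. We first show that, for every $\tau\in[b,1]$ and every measurable set $\Omega$ contained in an interval of length $T$,
\begin{equation}\label{eq:Omega}
\int_\Omega\|u(t)\|_\infty^2\dd t\le C_1(1+\tau^{3/2}|\Omega|).
\end{equation}
We may assume $\Omega\subset[0,T]$. Put $\Theta(t)=e^{-(1+\ii t)\tH}$. If $g\in L^2$ is supported in a unit cube with centre $y$, then by \eqref{eq:dia} the function $h=e^{-2\tH}g$ satisfies $\|h\|+\||x-y|^2h\|\lesssim\|g\|_1$, and also $\|\tH h\|\le\|e^{-\tH}g\|\lesssim\|g\|_1$. Applying Lemma~\ref{lem:pc} and summing over cubes, we get
\[
\|\Theta(t)\Theta(s)^*g\|_\infty\lesssim\bigl((1+|t-s|)^{-3/2}+\tau^{3/2}\bigr)\|g\|_1
\]
for all $g\in L^1\cap L^2$ and $s,t\in[0,T]$. Schur's test on $\Omega\times\Omega$ and duality give
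\begin{equation}\label{eq:TT}
\int_\Omega\|\Theta(t)g\|_\infty^2\dd t\lesssim(1+\tau^{3/2}|\Omega|)\|g\|^2,\qquad g\in L^2 .
\end{equation}
Let $v=e^Hu$, so that $\|v\|+\|v\|_\En\lesssim1$. Duhamel's formulas for the unitary groups and for the semigroups yield
\begin{align*}
u(t)=\Theta(t)v(0)&-\ii\int_0^t\Theta(t)e^{\ii s\tH}(H-\tH)v(s)\dd s\\
&-\int_0^1e^{-s\tH}(H-\tH)e^{-(1-s)H}v(t)\dd s .
\end{align*}
The first two terms obey \eqref{eq:Omega} by \eqref{eq:TT}, \eqref{eq:diffT} and Minkowski's inequality. The $L^\infty$ norm of the third is $\lesssim T^{-1}\int_0^1s^{-3/4}\dd s$, so it contributes $O(T^{-1})$. This proves \eqref{eq:Omega}.

By \eqref{eq:agmon}, $\|u(t)\|_\infty\le C_0$. For $0<\sigma\le C_0$ let $\Omega_\sigma=\{t\in I:\|u(t)\|_\infty>\sigma\}$. Put $\tau=c\sigma^{4/3}$, with $c$ so small that $\tau\le1$ and $C_1\tau^{3/2}\le\sigma^2/2$. If $\tau<b$, then $|\Omega_\sigma|\le1/b\lesssim\sigma^{-4/3}$. Otherwise cover $I$ by at most $2/\tau$ intervals of length $T$. By \eqref{eq:Omega}, each of them meets $\Omega_\sigma$ in a set of measure at most $2C_1\sigma^{-2}$. In both cases $|\Omega_\sigma|\lesssim\sigma^{-10/3}$. Since $7/2>10/3$, the integral $\int_0^{C_0}\sigma^{5/2}|\Omega_\sigma|\dd\sigma$ is bounded.
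\end{proof}

\section{Vanishing lemmas in space-time}
In this section $b>0$ is arbitrary and $b|I|\le1$. Proposition~\ref{prop:unit}, together with \eqref{eq:agmon}, \eqref{eq:duh} and \eqref{eq:dil}, gives
\begin{equation}\label{eq:dyadic}
\|P_Nu\|_{L^qL^\infty}\lesssim N^{\frac12-\frac2q}\|P_Nu\|_X,\qquad\tfrac72\le q\le\infty .
\end{equation}
The exponent $4$ lies in the interior of this range, which lets us sum over $N$.

\begin{theorem}\label{thm:Z}
Let $u\in X(I)$, and let $g_N$ be measurable functions with $0\le g_N(t)\le\|P_Nu(t)\|_\infty$. Then
\begin{equation}\label{eq:sum}
\Bigl\|\sum_Ng_N\Bigr\|_{L^4(I)}^2\lesssim\|u\|_X\sup_N\|g_N\|_{L^4(I)} .
\end{equation}
In particular,
\begin{equation}\label{eq:Z}
\|u\|_Z^2\lesssim\|u\|_X\sup_N\|P_Nu\|_Z\lesssim\|u\|_X^2 .
\end{equation}
\end{theorem}
\begin{proof}
Let $\beta=\sup_N\|g_N\|_{L^4}$ and $c_N=\|P_Nu\|_X$. For $N_1\le N_2\le N_3\le N_4$, H\"older's inequality and \eqref{eq:dyadic} give
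\[
\int_Ig_{N_1}g_{N_2}g_{N_3}g_{N_4}\le\beta^2\|g_{N_1}\|_{L^{14/3}}\|g_{N_4}\|_{L^{7/2}}\lesssim\beta^2\Bigl(\frac{N_1}{N_4}\Bigr)^{1/14}c_{N_1}c_{N_4}.
\]
There are at most $(1+\log_2(N_4/N_1))^2$ choices of $N_2,N_3$. Schur's test and \eqref{eq:sq} bound the total by $C\beta^2\|u\|_X^2$.
\end{proof}

The first inequality in \eqref{eq:Z} plays the part of the cocompactness lemma of \cite{DT}. The next two lemmas show that when a solution is small, its gradient is small in a weaker sense.

\begin{lemma}\label{lem:local}
Let $b\le1$, $|I|\le1$ and $\|z\|_{X(I)}\le1$. Let $Q$ be a unit cube and $3Q$ the concentric cube of side $3$. Then
\[
\|\nabla_Az\|_{L^2(I\times Q)}\lesssim\|z\|_{L^2(I\times3Q)}^{1/4}.
\]
\end{lemma}
\begin{proof}
Let $Q$ be centred at $0$. Consider first $u=e^{-\ii tH}f$ with $f=P_Nf$, $\|f\|=1$ and $N\ge1$. Take $\ell=1/N$. By Lemma~\ref{lem:gauge},
\[
\|(H-\tH)u\|\lesssim1,\qquad\|pu\|+\|\tilde Wu\|\lesssim N .
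\]
Fix $n\in\{1,2,3\}$, and let $\alpha=\arctan x_n$ and $\mathcal M=\alpha p_n+p_n\alpha$. Then $\|\mathcal Mu\|\lesssim N$, and \eqref{eq:comm} gives
\[
\ii[\tH,\mathcal M]=4p_n\alpha'p_n-\alpha'''+2\sum_j(p_j\alpha\tilde B_{jn}+\alpha\tilde B_{jn}p_j)-2\alpha\partial_n\tilde V .
\]
As an identity of quadratic forms this extends from $C_0^\infty$ to $D(\tH)$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\langle\mathcal Mu,u\rangle=2\re\langle-\ii\tH u,\mathcal Mu\rangle+O(N)=4\int\alpha'|p_nu|^2\dd x+O(N).
\]
We integrate in time and use $|\nabla_Au|\le|pu|+|a||u|$, to get $\|\nabla_Au\|_{L^2(I\times3Q)}\lesssim N^{1/2}$. By \eqref{eq:duh} it follows that $\|\nabla_AP_Nz\|_{L^2(I\times3Q)}\lesssim N^{-1/2}$.

For $M\ge1$ write $z=z_1+z_2$ with $z_1=P_{\le M}z$. Summing over $N>M$ gives $\|\nabla_Az_2\|_{L^2(I\times3Q)}\lesssim M^{-1/2}$. By Lemma~\ref{lem:weight}, $\|\nabla_A^2z_1\|\le\|Hz_1\|+\|Vz_1\|\lesssim M$. Let $\chi\in C_0^\infty(3Q)$ be real and equal to $1$ on $Q$. Put $d=\|\chi\nabla_Az\|_{L^2L^2}$ and $\delta=\|z\|_{L^2(I\times3Q)}$, and note that $\delta\lesssim1$ by \eqref{eq:sob}. Integrating by parts in the term with $z_1$, we obtain
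\[
d^2=\int_I\!\int\chi^2\nabla_Az\cdot\overline{\nabla_A(z_1+z_2)}\lesssim M\delta+M^{-1/2}d .
\]
So $d^2\lesssim M\delta+M^{-1}$, and we choose $M$ comparable to $\delta^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:product}
If $\|w\|_{X(I)}\le1$ and $\|z\|_{X(I)}\le1$, then $\|w\,\D z\|_{L^4L^2}\lesssim\|z\|_Z^{1/64}$.
\end{lemma}
\begin{proof}
The component $V^{1/2}wz$ has norm at most $\|z\|_Z$, and $\|z\|_Z\lesssim1$. For the other components apply \eqref{eq:sum} to $w$ and $g_N(t)=\|(P_Nw)\nabla_Az\|$. It remains to prove $\|g_N\|_{L^4}\lesssim\|z\|_Z^{1/32}$. This inequality is invariant under \eqref{eq:dil}, so we may assume $N=1$ and $b\le1$.

For $j\in\mathbb Z$ let $I_j=I\cap[j,j+1]$, and let $Q$ run over the unit cubes of the integer lattice. Put $\omega_{j,Q}=\|P_1w\|_{L^\infty(I_j\times Q)}$ and $\omega_j=\sup_Q\omega_{j,Q}$. We claim that
\begin{equation}\label{eq:omega}
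\sum_j\omega_j^{7/2}\lesssim1,\qquad\sup_j\sum_Q\omega_{j,Q}^2\lesssim1 .
\end{equation}
By \eqref{eq:duh} it suffices to treat $u=e^{-\ii tH}f$, with $f=P_1f$ and $\|f\|=1$, in place of $P_1w$. For $t\in I_j$ we have pointwise
\[
|u(t)|\le\int_j^{j+1}\bigl(|u(s)|+|Hu(s)|\bigr)\dd s .
\]
The intervals $[j,j+1]$ that meet $I$ have total length at most $3/b$. So the first bound follows from Proposition~\ref{prop:unit}, applied to $f$ and to $Hf$. The second holds because every $h=P_1h$ satisfies $|h|\le e^\Delta|e^Hh|$, and hence $\sum_Q\|h\|_{L^\infty(Q)}^2\lesssim\|h\|^2$.

By Lemma~\ref{lem:local} and \eqref{eq:omega},
\[
\int_{I_j}g_1^2\le\sum_Q\omega_{j,Q}^2\|\nabla_Az\|_{L^2(I_j\times Q)}^2\lesssim\|z\|_Z^{1/2}.
\]
As $g_1\le\omega_j$ on $I_j$, we conclude that
\[
\int_Ig_1^4\le\sum_j\omega_j^{7/2}\Bigl(\int_{I_j}g_1^2\Bigr)^{1/4}\lesssim\|z\|_Z^{1/8}.\qedhere
\]
\end{proof}

\section{Splitting off a profile}
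We shall need only the first step of a profile decomposition. The two theorems of this section describe the profile at the moment of concentration and at the remaining times.

\begin{theorem}\label{thm:profile}
Let $H_k\in\Hb_{b_k}$ and $b_k|I_k|\to0$. Let $u_k$ be bounded in $X_k(I_k)$, with $\inf_k\|u_k\|_{Z(I_k)}>0$. After passing to a subsequence and applying to each term a dilation, a time translation and a magnetic shift, the following holds. The sequence $(H_k)$ is asymptotically flat, $0\in I_k$, and
\[
u_k(0)=\iota_k\phi+r_k,\qquad0\ne\phi\in\En_\infty,\qquad r_k\to0\ \text{ in }L^2_{\rm loc}.
\]
Moreover,
\begin{equation}\label{eq:decouple}
\begin{split}
\|u_k(0)\|_{\En_k}^2&=\|\phi\|_{\En_\infty}^2+\|r_k\|_{\En_k}^2+o(1),\\
\|u_k(0)\|_6^6&=\|\phi\|_6^6+\|r_k\|_6^6+o(1).
\end{split}
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:evolve}
Let $(H_k)$ be asymptotically flat, $0\in I_k$ and $b_k|I_k|\to0$. Given $\phi\in\En_\infty$ and $h\in L^1(\R;\En_\infty)$, let $v$ and $v_k$ solve
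\begin{align*}
(\ii\partial_t-H_\infty)v&=h,&v(0)&=\phi,\\
(\ii\partial_t-H_k)v_k&=\iota_kh,&v_k(0)&=\iota_k\phi .
\end{align*}
Then $v_k$ is bounded in $X_k(I_k)$, $\D_kv_k(t)\to\D_\infty v(t)$ in $L^2$ locally uniformly in $t\in\R$, and $\|v_k-v\|_{Z(I_k)}\to0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Below $c$ and $C$ are positive constants independent of $k$. By \eqref{eq:Z} there are $N_k$ with $\|P_{N_k}u_k\|_Z\ge c$. After a dilation, $N_k=1$. Since $\|P_1u_k\|_Z\le C|I_k|^{1/4}$, we have $|I_k|\ge c$, and so $b_k\to0$. By \eqref{eq:dyadic}, $P_1u_k$ is bounded in $L^{7/2}L^\infty$. Hence $\|P_1u_k(t_k)\|_\infty\ge c$ for some $t_k\in I_k$, and we translate $t_k$ to $0$.

Let $g_k=e^{H_k}P_1u_k(0)$, which is bounded in $L^2$ and in $\En_k$. Since $|P_1u_k(0)|\le e^\Delta|g_k|$, the $L^2$ norm of $g_k$ on some unit ball is at least $c$. We apply the magnetic shift to the centre of this ball. Now $\|W_kg_k\|\le C$, and $W_k\ge W_k(0)-b_k$ for $|x|<1$. So $W_k(0)$ is bounded, and a subsequence of $(H_k)$ is asymptotically flat.

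On a further subsequence, $H_k^{1/2}u_k(0)\rightharpoonup H_\infty^{1/2}\phi$ in $L^2$ for some $\phi\in\En_\infty$. Let $\Phi(s)=e^ss^{-1/2}1_{(1/4,1]}(s)$. By Lemma~\ref{lem:limit}(i),
\[
g_k=\Phi(H_k)H_k^{1/2}u_k(0)\rightharpoonup\Phi(H_\infty)H_\infty^{1/2}\phi .
\]
As $g_k$ is bounded in $H^1_{\rm loc}$, Rellich's theorem shows that this limit is not zero. Thus $\phi\ne0$.

Put $r_k=u_k(0)-\iota_k\phi$. Then $H_k^{1/2}r_k\rightharpoonup0$, which gives the first line of \eqref{eq:decouple}. The sequence $r_k$ is bounded in $L^6$ and in $H^1_{\rm loc}$, so we may assume that it converges to some $r\in L^6$, in $L^2_{\rm loc}$ and almost everywhere. For $\psi\in C_0^\infty$, Lemma~\ref{lem:limit}(ii) gives
\[
\langle r,H_\infty\psi\rangle=\lim\langle r_k,H_k\psi\rangle=\lim\langle H_k^{1/2}r_k,H_k^{1/2}\psi\rangle=0 .
\]
So $(-\Delta+m^2)r=0$, and therefore $r=0$. The second line of \eqref{eq:decouple} follows from Lemma~\ref{lem:limit}(iii) and the Brezis--Lieb lemma \cite{BL}.
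\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:evolve}]
The bound in $X_k$ holds because $\iota_k$ is unitary. By Duhamel's formula and Lemma~\ref{lem:limit}(i), $H_k^{1/2}v_k\to H_\infty^{1/2}v$ in $L^2$, locally uniformly in $t$. This means that $\|v_k-\iota_kv\|_{\En_k}\to0$, and the convergence of $\D_kv_k$ follows from Lemma~\ref{lem:limit}(iii).

Let $T_k=|I_k|$. By \eqref{eq:Z} and its Euclidean counterpart on $\R$ \cite[Lemmas 3.1 and 3.2]{CKSTT}, the quantity
\[
\epsilon_k(f)=\|e^{-\ii tH_k}\iota_kf-e^{-\ii tH_\infty}f\|_{Z([-T_k,T_k])}
\]
is at most $C\|f\|_{\En_\infty}$. Also $\|v_k-v\|_{Z(I_k)}\le\epsilon_k(\phi)+\int_\R\epsilon_k(h(s))\dd s$. By dominated convergence and density it suffices to show that $\epsilon_k(\psi)\to0$ for $\psi\in C_0^\infty$. By Lemma~\ref{lem:limit}(ii) we may replace $\iota_k\psi$ by $\psi$.

The resolvents $R_k=(1+H_k)^{-1}$ are uniformly bounded from $L^2$ to $L^\infty$. They converge strongly to $R_\infty$ as operators between these spaces, because $R_k(1+H_\infty)\chi-\chi=R_k(H_\infty-H_k)\chi$ for $\chi\in C_0^\infty$. So for each $t$,
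\[
e^{-\ii tH_k}\psi=R_ke^{-\ii tH_k}(1+H_k)\psi\to e^{-\ii tH_\infty}\psi\quad\text{in }L^\infty,
\]
with a uniform bound. This gives convergence in $Z([-T,T])$ for every $T$.

By Proposition~\ref{prop:unit} for $P_{\le1}\psi$ and by \eqref{eq:dyadic} for $N>1$, the sequence $e^{-\ii tH_k}\psi$ is bounded in $L^{7/2}([-T_k,T_k];L^\infty)$. Corollary~\ref{cor:ext} then yields, for $T\ge1$,
\[
\int_{T\le|t|\le T_k}\|e^{-\ii tH_k}\psi\|_\infty^4\dd t\le C_\psi\bigl(T^{-3/2}+(b_kT_k)^{1/8}\bigr)^{1/2}.
\]
Since $e^{-\ii tH_\infty}\psi\in Z(\R)$, we conclude by letting $k\to\infty$ and then $T\to\infty$.
\end{proof}

\section{Applications to the Cauchy problem}
Set $F(u)=\mu|u|^4u$ and
\[
E(u)=\frac12\int\bigl(|\nabla_Au|^2+V|u|^2\bigr)\dd x+\frac\mu6\int|u|^6\dd x .
\]
A \emph{solution} of \eqref{eq:nls} on $I$ is a function $u\in C(I;\En)\cap Z(I)$ that satisfies \eqref{eq:duh} with $h=F(u)$.

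\subsection{The local problem}
By the chain rule, $\D F(u)=F'(u)\D u$, where
\[
F'(u)(\xi,\zeta)=\mu\bigl(3|u|^4\xi+2|u|^2u^2\bar\xi,\ |u|^4\zeta\bigr),\qquad(\xi,\zeta)\in\mathbb C^3\times\mathbb C .
\]
This real-linear map does not involve $A$ or $V$, and
\begin{equation}\label{eq:Fprime}
|F'(u)-F'(v)|\lesssim(|u|+|v|)^3|u-v| .
\end{equation}
For $b|I|\le1$ we deduce, using \eqref{eq:Z} in the second line,
\begin{align}
\|F(u)\|_{L^1\En}&\le5\|u\|_Z^4\|u\|_{L^\infty\En},\label{eq:F1}\\
\|F(u)-F(v)\|_{L^1\En}&\lesssim(\|u\|_Z+\|v\|_Z)^3(\|u\|_X+\|v\|_X)\|u-v\|_X,\label{eq:F2}
\end{align}
and
\begin{multline}\label{eq:F3}
\|F(v+w)-F(v)-F(w)\|_{L^1\En}\\
\lesssim(\|v\|_Z+\|w\|_Z)^3\bigl(\|v\,\D w\|_{L^4L^2}+\|w\,\D v\|_{L^4L^2}\bigr).
\end{multline}
In particular every solution belongs to $X(I)$.

\begin{lemma}\label{lem:stab}
For every $K$ there are $\epsilon,C>0$ with the following property. Let $b|I|\le1$, $t_0\in I$ and $\|\hat u\|_{X(I)}\le K$. If $u$ is a solution on $I$ and
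\[
\delta=\|u(t_0)-\hat u(t_0)\|_\En+\|(\ii\partial_t-H)\hat u-F(\hat u)\|_{L^1\En}\le\epsilon,
\]
then $\|u-\hat u\|_{X(I)}\le C\delta$.
\end{lemma}
\begin{proof}
We consider $t\ge t_0$, the other side being similar. Let $\theta>0$ be small in terms of $K$. By \eqref{eq:Z} we can divide this part of $I$ into $O(1+K^4/\theta^4)$ intervals $[t_j,t_{j+1}]$ on which $\|\hat u\|_Z\le\theta$. By \eqref{eq:F2}, the continuous function $d(t)=\|u-\hat u\|_{X([t_j,t])}$ satisfies
\[
d\le d(t_j)+2\delta+C(\theta+d)^3(K+d)\,d .
\]
The last term is at most $d/2$ as long as $d\le\theta$. So if $d(t_j)+2\delta<\theta/2$, then $d(t_{j+1})\le2d(t_j)+4\delta$. For small $\epsilon$ this can be iterated over all $j$.
\end{proof}

\begin{proposition}\label{prop:lwp}
Every $u_0\in\En$ is the initial value of a unique maximal solution. If an endpoint of its interval of existence is finite, the $Z$ norm is infinite near that endpoint. The quantities $\|u(t)\|$ and $E(u(t))$ are constant, and for every real bounded Lipschitz function $\chi$,
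\begin{equation}\label{eq:mass}
\Bigl|\frac{\mathrm d}{\mathrm dt}\|\chi u\|^2\Bigr|\le4\|\chi u\nabla\chi\|\,\|\nabla_Au\| .
\end{equation}
\end{proposition}
\begin{proof}
Let $\theta$ be small in terms of $\|u_0\|_\En$. By \eqref{eq:Z}, $\|e^{-\ii tH}u_0\|_{Z(I)}\le\theta$ on a short interval $I$ around $0$. By \eqref{eq:F1} and \eqref{eq:F2}, the Duhamel map is a contraction of the ball $\|u-e^{-\ii tH}u_0\|_X\le\theta$. Uniqueness is Lemma~\ref{lem:stab} with $\delta=0$. If the $Z$ norm stays finite up to a finite time, then \eqref{eq:F1} and Gronwall's inequality give $F(u)\in L^1\En$ up to that time. So $u$ has a limit in $\En$ and can be continued.

By \eqref{eq:sob}, $Hu+F(u)\in C(I;\En^*)$. Testing the equation with $\chi^2u$ gives \eqref{eq:mass}, and with it conservation of $\|u\|$. Since $e^{\ii tH}u\in W^{1,1}(I;\En)$, the derivative of $\frac12\|u\|_\En^2$ is $\re\langle u,-\ii F(u)\rangle_\En$. For $u_N=P_{\le N}u$ we have
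\[
\frac{\mathrm d}{\mathrm dt}\frac\mu6\|u_N\|_6^6=\re\langle P_{\le N}F(u_N),-\ii(Hu+F(u))\rangle .
\]
As $N\to\infty$ we have $u_N\to u$ in $X$, and so $P_{\le N}F(u_N)\to F(u)$ in $L^1\En$. The right hand side thus tends in $L^1(I)$ to $\re\langle F(u),-\ii u\rangle_\En$. The two derivatives add up to zero.
\end{proof}

\subsection{The global problem}

\begin{theorem}\label{thm:defoc}
Assume $\mathbf{(B)}$ and $\mathbf{(V)}$, and let $\mu=1$. For every $u_0\in\En$, equation \eqref{eq:nls} has a unique solution $u\in C(\R;\En)\cap L^4_{\rm loc}(\R;L^\infty)$ with $u(0)=u_0$. It conserves mass and energy. For every compact $I$, the map $u_0\mapsto u\in C(I;\En)\cap Z(I)$ is Lipschitz on bounded sets. If $H\in\Hb_b$, then
\begin{equation}\label{eq:main}
\int_I\|u(t)\|_\infty^4\dd t\le C(1+b|I|),
\end{equation}
where $C$ depends only on $\kappa$ and on an upper bound for $E(u_0)$.
\end{theorem}

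\begin{theorem}\label{thm:foc}
Assume $\mathbf{(B)}$, $\mathbf{(V)}$ and $V\ge0$, and let $\mu=-1$. If $u_0\in\En$ satisfies
\begin{equation}\label{eq:below}
\int\bigl(|\nabla_Au_0|^2+V|u_0|^2\bigr)\dd x<S,\qquad E(u_0)<S/3,
\end{equation}
then \eqref{eq:nls} has a unique solution $u\in C(\R;\En)\cap L^4_{\rm loc}(\R;L^\infty)$ with $u(0)=u_0$.
\end{theorem}

The numbers $S$ and $S/3$ are the Dirichlet integral and the energy of the Euclidean ground state. Before the proof we state the Euclidean result on which it rests. It is \cite[Theorem 1.1]{CKSTT} for $\mu=1$, and the main theorem of \cite{SZ} for $\mu=-1$.

\begin{proposition}\label{prop:eucl}
Let $\phi\in\dot H^1(\R^3)$. If $\mu=-1$, assume that $\phi$ satisfies \eqref{eq:below} with $A=0$ and $V=0$. Then $\ii\partial_tv=-\Delta v+F(v)$ has a solution $v\in C(\R;\dot H^1)\cap L^{10}(\R\times\R^3)$ with $v(0)=\phi$.
\end{proposition}

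The Euclidean Strichartz estimates then give $v\in L^\infty(\R;\dot H^1)\cap Z(\R)$ and $\nabla v\in L^2(\R;L^6)$. If $\phi\in L^2$, they also show that $v$ is bounded and continuous in $L^2$. See \cite[Section 3]{CKSTT}, where the sign of $\mu$ plays no role in these facts.

\begin{proof}[Proof of Theorems~\ref{thm:defoc} and \ref{thm:foc}]
By Remark~\ref{rem:norm} we may assume $H\in\Hb_b$. For $\mu=-1$ we take $\kappa$ so small that \eqref{eq:below} survives the addition of $\kappa b$ to $V$.

For $\mu=1$ call every function admissible, and put $L_{\max}=\infty$. For $\mu=-1$ call a function admissible if it satisfies \eqref{eq:below}, and put $L_{\max}=S/3$. In the latter case \eqref{eq:sob} gives $E(f)\ge\gamma(\|f\|_\En^2)$, where $\gamma(s)=s/2-s^3/(6S^2)$. On $[0,S]$ this function increases to $S/3$ and satisfies $\gamma(s)\ge s/3$. So in both cases the flow preserves admissibility, and admissible functions satisfy $\|f\|_\En^2\le3E(f)$.

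Call a number $L\in[0,L_{\max})$ \emph{good} if there are $C$ and $\epsilon\in(0,1]$ with the following property: $\|u\|_{Z(I)}\le C$ for all $b>0$, all $H\in\Hb_b$, all $I$ with $b|I|\le\epsilon$, and all admissible solutions $u$ on $I$ with $E(u)\le L$. If $L$ is good, then subdividing $I$ gives \eqref{eq:main} for such solutions. They are then global by Proposition~\ref{prop:lwp}, and Lipschitz dependence follows from \eqref{eq:F1} and Lemma~\ref{lem:stab}. So we have to show that every $L$ is good.

The number $0$ is good. Let $L_*$ be the supremum of the good numbers, and suppose that $L_*<L_{\max}$. Then there are $H_k\in\Hb_{b_k}$ and admissible solutions $u_k$ on intervals $I_k$ with
\begin{equation}\label{eq:contra}
b_k|I_k|\to0,\qquad\limsup E_k(u_k)\le L_*,\qquad\|u_k\|_{Z(I_k)}\to\infty .
\end{equation}

\emph{Step 1: the splitting.} Choose $I_k'\subset I_k$ with $\|u_k\|_{Z(I_k')}=1$. By \eqref{eq:F1}, $u_k$ is bounded in $X_k(I_k')$, so Theorem~\ref{thm:profile} applies on $I_k'$. Its transformations do not affect \eqref{eq:contra}. Thus $(H_k)$ is asymptotically flat, $0\in I_k$ and $u_k(0)=\iota_k\phi+r_k$. By \eqref{eq:decouple},
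\[
E_k(u_k)=E_\infty(\phi)+E_k(r_k)+o(1).
\]
If $\mu=-1$, then $\limsup\|u_k(0)\|_{\En_k}^2\le\gamma^{-1}(L_*)<S$, and by \eqref{eq:decouple} the same bound holds for $\phi$ and $r_k$. So in both cases $E_\infty(\phi)>0$, and $E_k(r_k)\ge0$ for large $k$. It follows that $E_\infty(\phi)\le L_*$, and that for large $k$ the function $r_k$ is admissible with
\[
E_k(r_k)\le L_*-\tfrac12E_\infty(\phi).
\]
The number on the right is good. Hence the solutions $w_k$ with $w_k(0)=r_k$ are global and bounded in $X_k(I_k)$.

\emph{Step 2: the profile.} Proposition~\ref{prop:eucl} applies to $\phi$. Multiplying the solution by $e^{-\ii m^2t}$, we obtain a bounded $v\in C(\R;\En_\infty)$ with
\[
(\ii\partial_t-H_\infty)v=F(v),\qquad v(0)=\phi,\qquad v\in Z(\R).
\]
In particular $F(v)\in L^1(\R;\En_\infty)$. Let $v_k$ be given by Theorem~\ref{thm:evolve} with $h=F(v)$. By \eqref{eq:Fprime}, at almost every time
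\begin{multline*}
\|\D_kF(v_k)-\D_\infty F(v)\|\lesssim(\|v_k\|_\infty+\|v\|_\infty)^3\|v_k-v\|_\infty\|\D_kv_k\|\\
+\|v\|_\infty^4\|\D_kv_k-\D_\infty v\| .
\end{multline*}
By Theorem~\ref{thm:evolve} and dominated convergence, the integral of the right hand side over $I_k$ tends to zero. By Lemma~\ref{lem:limit}(iii), also $\D_k\iota_kF(v)\to\D_\infty F(v)$ in $L^1(\R;L^2)$. Therefore
\begin{equation}\label{eq:vk}
\|(\ii\partial_t-H_k)v_k-F(v_k)\|_{L^1(I_k;\En_k)}\to0 .
\end{equation}

\emph{Step 3: the remainder vanishes locally.} Let $\chi\in C_0^\infty$ be real and equal to $1$ on the unit ball, and let $\chi_R=\chi(\cdot/R)$. By \eqref{eq:mass},
\[
\|\chi_Rw_k(t)\|\le\|\chi_Rr_k\|+C|t|/R .
\]
Letting $k\to\infty$ and then $R\to\infty$, we see that $w_k(t)\to0$ in $L^2_{\rm loc}$, locally uniformly in $t$. Lemma~\ref{lem:local} and the local boundedness of $V_k$ show that $1_{I_k}\D_kw_k\to0$ in $L^2_{\rm loc}(\R\times\R^3)$. As $\D_kw_k$ is bounded in $L^\infty L^2$, we get
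\begin{equation}\label{eq:wk}
\|Gw_k\|_{L^4(I_k;L^2)}+\|G\,\D_kw_k\|_{L^4(I_k;L^2)}\to0
\end{equation}
for every bounded function $G$ with compact support in $\R\times\R^3$.

\emph{Step 4: the interaction.} We claim that
\begin{equation}\label{eq:inter}
\|v_k\D_kw_k\|_{L^4(I_k;L^2)}+\|w_k\D_kv_k\|_{L^4(I_k;L^2)}\to0 .
\end{equation}
For almost every $t$ we have $v(t)\in W^{1,6}$, so $v(t,x)\to0$ as $|x|\to\infty$. By dominated convergence, $v$ is a limit in $Z(\R)$ of bounded functions with compact support. As $\|v_k-v\|_{Z(I_k)}\to0$, the first term in \eqref{eq:inter} tends to zero by \eqref{eq:wk}.

For the second term fix $T$. On $[-T,T]$ we have $\D_kv_k\to\D_\infty v$ in $L^\infty L^2$. The limit is continuous in time, so it can be approximated in the same norm by bounded functions with compact support. Since $w_k$ is bounded in $Z(I_k)$, the contribution of $I_k\cap[-T,T]$ tends to zero by \eqref{eq:wk}. On the intervals $I_k\cap\{\pm t\ge T\}$ we use Lemma~\ref{lem:product}. The upper limit of their contribution is at most $C\|v\|_{Z(\{|t|\ge T\})}^{1/64}$, which tends to zero as $T\to\infty$. This proves \eqref{eq:inter}.

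Let $\hat u_k=v_k+w_k$. This sequence is bounded in $X_k(I_k)$, and $\hat u_k(0)=u_k(0)$. By \eqref{eq:vk}, \eqref{eq:inter} and \eqref{eq:F3},
\[
\|(\ii\partial_t-H_k)\hat u_k-F(\hat u_k)\|_{L^1(I_k;\En_k)}\to0 .
\]
Lemma~\ref{lem:stab} and \eqref{eq:Z} now show that $\|u_k\|_{Z(I_k)}$ is bounded, which contradicts \eqref{eq:contra}.
\end{proof}

\section*{Appendix: two examples}
In both examples $V=0$ and $H=-\nabla_A^2$.

We first show that the usual Strichartz estimates fail for a smooth periodic field. Let $A=(0,1-\cos x_1,0)$, so that $B=(0,0,\sin x_1)$. For $0\ne\chi\in C_0^\infty(\R^2)$ and $n\ge1$ put
\[
u_n=n^{1/8}e^{\ii(nx_2-(n^2+\sqrt n)t)}e^{-\sqrt n\,x_1^2/2}\chi(x_2-2nt,x_3).
\]
The Gaussian factor is an eigenfunction of $-\partial_1^2+nx_1^2$ with eigenvalue $\sqrt n$. Hence $(H-\ii\partial_t)u_n$ is obtained from $u_n$ by applying to the factor $\chi$ the operator
\[
n(2-2\cos x_1-x_1^2)+(1-\cos x_1-\ii\partial_2)^2-\partial_3^2 .
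\]
The first term is $O(nx_1^4)$. So $u_n$ and $(\ii\partial_t-H)u_n$ are bounded in $L^2$, uniformly in $n$ and $t$. On the other hand, $\|u_n(t)\|_r=c_rn^{\frac18-\frac1{4r}}\to\infty$ for $r>2$. By \eqref{eq:duh}, $e^{-\ii tH}$ is unbounded from $L^2$ to $L^q([0,1];L^r)$ for all $q\ge1$ and $r>2$.

Next we show that no growth of the field can be allowed in our bounds. Let $\omega\ge0$ be any function with $\omega(s)\to\infty$ as $s\to\infty$. We construct a smooth field with $|B(x)|\le\omega(|x|)$, and data of bounded mass and energy whose linear evolutions are unbounded in $Z([0,1])$. The argument applies equally to any energy conserving solutions of the defocusing equation with these data.

Take $\zeta\in C_0^\infty(\{1<|x|<6\})$ equal to $1$ for $2\le|x|\le5$, and let $A_n=\frac n2\zeta(x)(-x_2,x_1,0)$. Suppose that $A=A_n$ for $|x|<6$. In the shell $2<|x|<5$ the field is constant and of size $n$. So $n\|g\|^2\le\|\nabla_Ag\|^2$ for $g$ supported there. With a cutoff and \eqref{eq:sob} this gives
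\[
n\int_{3<|x|<4}|u|^2\dd x\le C\|\nabla_Au\|^2 .
\]
Fix $0\ne f\in C_0^\infty(\{|x|<1\})$, and let $u$ be the evolution of $f$. Then $\|\nabla_Au(t)\|$ is bounded uniformly in $n$ and $t$. We apply \eqref{eq:mass} with a cutoff $\chi$ equal to $1$ for $|x|\le3$ and to $0$ for $|x|\ge4$. It shows that $\|\chi u\|^2$ changes at a rate $O(n^{-1/2})$. Therefore $\|u(t)\|_\infty\ge c$ for $0\le t\le c\sqrt n$, and the $Z$ norm on this interval is at least $c'n^{1/8}$.

Finally, let $A=\sum_nnA_n(n(x-y_n))$. We choose the points $y_n\to\infty$ so that the balls $\{|x-y_n|<6\}$ are disjoint and $|B(x)|\le\omega(|x|)$. By scaling, the data $n^{1/2}f(n(x-y_n))$ have the required properties.

\end{document}
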